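\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{enumerate}
\usepackage{hyperref}

\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\supp}{supp}
\def\D{\Delta_f}
\def\na{\nabla}
\def\p{\partial}
\def\la{\langle}
\def\ra{\rangle}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\T{\mathbb{T}}
\def\cM{\mathcal{M}}

\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}

\begin{document}

\title{Bounded and unbounded curvature on four-dimensional\\ steady Ricci solitons}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Chan, Ma, and Zhang proved that $|{\Rm}|\le cR$ on a complete non-Ricci-flat $4$-dimensional steady gradient Ricci soliton with bounded curvature. We first show that the curvature need only be bounded on the set where $|\na f|$ is small. This follows from a universal local estimate, which requires no noncollapsing. We then show that the remaining hypothesis cannot be dropped, by constructing complete steady gradient K\"ahler-Ricci solitons of complex dimension two with proper potential function and unbounded Ricci curvature. These solitons have infinite topological type, and their Riemann curvature can grow faster than any prescribed function of the distance.
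\end{abstract}

\section{Introduction}

A steady gradient Ricci soliton $(M^n,g,f)$ is a connected Riemannian manifold together with a smooth function $f$ such that
\begin{equation}\label{soliton}
\Ric+\na^2f=0.
\end{equation}
When $g$ is complete, the flow $\Phi_t$ of $\na f$ exists for all time and $g_t=\Phi_t^*g$ is an eternal Ricci flow, the \emph{canonical form} of the soliton. Such flows serve as models for Type II singularities. The function $R+|\na f|^2$ is constant \cite{Ham95}, and $R\ge0$ \cite{Che09}. If $g$ is not Ricci flat, then $R>0$, and we scale the metric so that
\begin{equation}\label{normal}
R+|\na f|^2=1.
\end{equation}
The scalar curvature is thus always bounded, and the question is how much of the curvature tensor it controls.

In dimension three, complete steady solitons have nonnegative sectional curvature by Chen's localization \cite{Che09} of the Hamilton-Ivey estimate. They therefore satisfy
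\begin{equation}\label{pinch}
|{\Rm}|\le cR\quad\text{on }M
\end{equation}
for some constant $c$. In dimension four the curvature may change sign, yet Munteanu-Wang \cite{MW15} obtained \eqref{pinch} for shrinking solitons with bounded scalar curvature. Their method was carried over to the steady case by Cao-Cui \cite{CC20}. For non-Ricci-flat $4$-dimensional steady solitons, \eqref{pinch} was proved by Chan \cite{Cha19} when $R\to0$ at infinity, and by Cao \cite{Cao25} when $\Ric>0$ and $R$ attains its maximum. The most general criterion known to us is the following.

\begin{Theorem}\cite[Theorem 1.3]{CMZ21}\label{CMZ}
If a complete non-Ricci-flat steady gradient Ricci soliton $(M^4,g,f)$ satisfies $\sup_M|{\Rm}|<\infty$, then \eqref{pinch} holds for some constant $c$.
\end{Theorem}

By \cite{CFSZ20}, this applies to all non-Ricci-flat steady singularity models in dimension four. The introduction of \cite{CMZ21} raises the questions of whether a $4$-dimensional soliton always has bounded curvature, and whether \eqref{pinch} always holds. Since $R\le 1$, the theorem of Munteanu-Wang suggests a positive answer for non-Ricci-flat steady solitons. We shall see that the curvature is indeed controlled away from the region where $\na f$ almost vanishes, but that the answer to both questions is negative. For $\delta\in(0,1)$, put
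\[
Z_\delta:=\{|\na f|\le\delta\}=\{R\ge1-\delta^2\}.
\]

\begin{Theorem}\label{local}
Let $(M^4,g,f)$ be a complete steady gradient Ricci soliton which is not Ricci flat and is normalized by \eqref{normal}. Let $\delta\in(0,1)$.
\begin{enumerate}[(1)]
\item There is a numerical constant $C$ such that, for all $p\notin Z_\delta$,
\[
|{\Rm}|(p)\le e^{C\delta^{-6}}\max\left\{1,\ d(p,Z_\delta)^{-2}\right\},
\]
where $d(p,\emptyset)=\infty$.
\item The estimate \eqref{pinch} holds for some $c$ if and only if $|{\Rm}|$ is bounded on $Z_\delta$.
\end{enumerate}
\end{Theorem}

Part (2) is applicable without any knowledge of $\Rm$ when some $Z_\delta$ is compact.

\begin{Corollary}\label{cor}
A soliton as in Theorem \ref{local} satisfies \eqref{pinch} whenever $\limsup_{p\to\infty}R(p)<1$.
\end{Corollary}

\begin{Remark}
Corollary \ref{cor} contains the result of \cite{Cha19} quoted above. It also contains that of \cite{Cao25}, because in that case $f$ is strictly concave and has a critical point. Theorem \ref{local}(1) has no analogue in dimension six, as one sees by multiplying the cigar soliton with a highly curved Eguchi-Hanson space.
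\end{Remark}

Our main result says that the hypothesis in Theorem \ref{local}(2) can fail, even when $f$ is proper, and that it cannot be replaced by an a priori growth estimate. Let $\cM$ be the toric surface whose fan has the rays spanned by $(-k,1)$, $k\in\Z$. It is simply connected and contains an infinite chain of $(-2)$-curves $D_k$, so that $b_2(\cM)=\infty$. We write $o_k$ for the point $D_k\cap D_{k+1}$.

\begin{Theorem}\label{example}
Let $F:[0,\infty)\to[0,\infty)$ be any nondecreasing function. Then $\cM$ carries a complete steady gradient K\"ahler-Ricci soliton $(g,f)$ satisfying \eqref{normal}, with the following properties.
\begin{enumerate}[(1)]
\item $0<R\le1$, and $f\to-\infty$ at infinity.
\item The eigenvalues of $\Ric$ at $o_k$ are $\frac{k+1}2$ and $-\frac k2$, each with multiplicity two. In particular, $\Ric$ is bounded neither from above nor from below.
\item $\sup_{B(o_0,r)}|{\Rm}|\ge F(r)$ for all large $r$.
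\end{enumerate}
\end{Theorem}

Products with Euclidean spaces give complete steady solitons with unbounded Ricci curvature in every dimension $n\ge4$. By \eqref{pinch} there are none in lower dimensions.

Theorem \ref{example} comes from an existence theorem in which the areas of the curves $D_k$ are prescribed. Let $(a_k)_{k\in\Z}$ be strictly increasing, with $a_{-1}<0<a_0$ and $a_k\to\pm\infty$ as $k\to\pm\infty$. Let $h\ge0$ be the convex piecewise linear function which vanishes at $0$ and has slope $k$ on $[a_{k-1},a_k]$.

\begin{Theorem}\label{exist}
Assume that, for some $A>0$ and $\gamma\in(1,2)$,
\begin{equation}\label{growth}
h(x)\le A(1+|x|^\gamma)\quad\text{for all }x\in\R.
\end{equation}
Then $\cM$ carries a complete torus-invariant steady gradient K\"ahler-Ricci soliton satisfying \eqref{normal} and properties (1) and (2) of Theorem \ref{example}, for which $D_k$ has area $4\pi(a_k-a_{k-1})$.
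\end{Theorem}

These metrics are soliton counterparts of the Ricci-flat metrics of infinite topological type found by Anderson-Kronheimer-LeBrun \cite{AKL89}. Their construction sums solutions of a linear equation, whereas ours has to deal with a nonlinear one. Steady solitons on resolutions of $\C^2/\Gamma$, where $\Gamma\subset SU(2)$ is finite, were obtained by Biquard-Macbeth \cite{BM17} in small K\"ahler classes and by Conlon-Deruelle \cite{CD20} in all K\"ahler classes. We obtain our examples as limits of the latter. For other work on toric steady solitons see \cite{Ust22,AC23}. Reductions of soliton equations by a circle action, related to the one used below, appear in \cite{SU20,Tra26}.

\begin{Remark}
We do not decide whether \eqref{pinch} can fail on a non-Ricci-flat $4$-dimensional steady soliton with bounded Ricci curvature, or on one of finite topological type.
\end{Remark}

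Here is an outline of the arguments. Where $\na f\ne0$, the Chern-Gauss-Bonnet integrand is a divergence. This lets us bound the $L^2$ norm of $\Rm$ by that of $\Ric$. If the curvature is large at a point, then $\Ric$ must carry a definite scale-invariant amount of energy on every larger scale, and the equation $\D R=-2|{\Ric}|^2$ limits the number of such scales. Localizing the Chern-Gauss-Bonnet formula is an idea of Cheeger-Tian \cite{CT06} for Einstein metrics, and it has been used for shrinking solitons in \cite{HM11,Hua17,GJ17}.

For the examples, a partial Legendre transform turns the toric soliton equation into
\[
(\ln E)_{xx}+tE_{tt}=0\quad\text{for }t>0,\qquad E(x,0)=e^{h(x)},
\]
where $E=e^{-f}$. This equation has explicit solutions on vertical strips which blow up along both sides. Comparing with a sequence of them bounds the potentials of the Conlon-Deruelle solitons independently of the number of exceptional curves. The limit is complete because its potential is proper and $1$-Lipschitz.

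Theorem \ref{local} is proved in Section 2. Section 3 treats the solitons with finitely many exceptional curves and establishes the uniform bound on their potentials. In Section 4 we pass to the limit and prove Theorems \ref{exist} and \ref{example}.

\section{Curvature estimates away from the almost critical set}

In this section $(M^4,g,f)$ is as in Theorem \ref{local}, and $c,C$ denote positive numerical constants. We write $\D=\Delta-\na_{\na f}$, and $V(p,r)$ for the volume of $B(p,r)$. We shall use the standard identities
\begin{equation}\label{ids}
\D R=-2|{\Ric}|^2,\qquad \D\Ric=\Rm*\Ric.
\end{equation}
As $|\na f|\le1$, the measures $dg$ and $e^{-f}dg$ are comparable on a unit ball, up to a constant factor. The volume comparison theorem of Wei-Wylie \cite[Theorem 1.2]{WW09} therefore gives
\begin{equation}\label{vol}
V(p,r)\le C(r/\rho)^4\,V(p,\rho)\quad\text{for }0<\rho\le r\le1.
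\end{equation}

\begin{Lemma}\label{scales}
For every $p\in M$,
\[
\int_0^1\left(\frac{r^2}{V(p,r)}\int_{B(p,r)}|{\Ric}|^2\,dg\right)\frac{dr}r\le C.
\]
\end{Lemma}

\begin{proof}
Let $H_t$ be the minimal heat kernel of $\D$ with respect to $e^{-f}dg$. The function $R$ is a nonnegative stationary solution of $(\p_t-\D)R=2|{\Ric}|^2$. Applying the maximum principle on an exhaustion of $M$ by compact domains, we get
\[
2\int_0^1\!\!\int_MH_t(p,\cdot)\,|{\Ric}|^2e^{-f}dg\,dt\le R(p)\le1.
\]
Since $\Ric+\na^2f-df\otimes df\ge-g$, the weighted manifold satisfies the curvature-dimension condition $CD(-1,5)$. By the Gaussian lower bound \cite[Theorem 1.2]{JLZ16}, for $t\le1$ the function $H_t(p,\cdot)$ is bounded below on $B(p,\sqrt t)$ by $c$ divided by the weighted volume of this ball. The lemma follows on putting $t=r^2$.
\end{proof}

\begin{Lemma}\label{CGB}
If $r\le1$ and $|\na f|\ge\delta$ on $B(p,r)$, then
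\[
\int_{B(p,r/2)}|{\Rm}|^2\,dg\le C\delta^{-6}r^{-2}\int_{B(p,r)}|{\Ric}|^2\,dg.
\]
\end{Lemma}

\begin{proof}
Take a Lipschitz function $0\le\phi\le1$ with compact support in $B(p,r)$, equal to $1$ on $B(p,r/2)$, and with $|\na\phi|\le4/r$. Set
\[
I=\int\phi^4|{\Rm}|^2,\qquad J=r^{-2}\int\phi^2|{\Ric}|^2,\qquad K=\int\phi^4|{\Ric}|^4,\qquad L=\int\phi^4|{\na\Ric}|^2.
\]
We write $|{\Ric}|^4=-|{\Ric}|^2R_{ij}\na_i\na_jf$ and integrate by parts. As $|\na f|\le1$, this gives
\[
K\le C\int\phi^4|{\Ric}|^2|{\na\Ric}|+\frac Cr\int\phi^3|{\Ric}|^3\le CK^{1/2}\left(L^{1/2}+J^{1/2}\right),
\]
so $K\le C(L+J)$. Next we pair the equation $\Delta\Ric=\na_{\na f}\Ric+\Rm*\Ric$ with $\phi^4\Ric$. Using $r\le1$, we obtain
\[
L\le CI^{1/2}K^{1/2}+CL^{1/2}J^{1/2},
\]
so $L\le C(I^{1/2}K^{1/2}+J)$. Together these inequalities yield
\begin{equation}\label{KIJ}
K\le C(I+J).
\end{equation}

On $B(p,r)$ the unit vector field $e=\na f/|\na f|$ is smooth, and $|\na e|\le\delta^{-1}|{\Ric}|$. By Chern's transgression formula \cite{Che44}, the Euler form equals $d\Pi$, where the $3$-form $\Pi$ is a universal linear combination of the forms
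\[
\epsilon_{ijkl}\,e^i\,\na e^j\wedge\na e^k\wedge\na e^l\qquad\text{and}\qquad\epsilon_{ijkl}\,e^i\,\na e^j\wedge\Omega^{kl},
\]
and $\Omega$ is the curvature form. The Hodge dual of $\Pi$ does not depend on the local orientation. Thus there is a vector field $Y$ on $B(p,r)$ with
\[
\operatorname{div}Y=|{\Rm}|^2-4|{\Ric}|^2+R^2,\qquad |Y|\le C\left(\delta^{-1}|{\Rm}||{\Ric}|+\delta^{-3}|{\Ric}|^3\right).
\]
Multiplying by $\phi^4$, integrating, and using \eqref{KIJ}, we find
\[
I\le4J+\frac Cr\int\phi^3|Y|\le4J+C\delta^{-3}\left(I^{1/2}+K^{1/2}\right)J^{1/2}\le4J+C\delta^{-3}(I+J)^{1/2}J^{1/2}.
\]
Hence $I\le C\delta^{-6}J$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{local}}]
(1) Let $r_0=\min\{1,d(p,Z_\delta)\}$. We may assume that $\Rm(p)\neq0$. Let $q$ maximize $(r_0-d(p,\cdot))^2|{\Rm}|$ on the closure of $B(p,r_0)$, and put
\[
\rho_0=\tfrac12\big(r_0-d(p,q)\big),\qquad\rho=|{\Rm}|(q)^{-1/2}.
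\]
On $B(q,\rho_0)$ we have $|\na f|\ge\delta$ and $|{\Rm}|\le4\rho^{-2}$. Moreover $r_0^2|{\Rm}|(p)\le4(\rho_0/\rho)^2$. It is therefore enough to prove $\ln(\rho_0/\rho)\le C\delta^{-6}$, and we may assume that $\rho\le\rho_0/2$.

The flow $\Phi_t$ has speed at most $1$. So the canonical form satisfies $|{\Rm}|\le4\rho^{-2}$ on $B(q,\rho)\times[-\rho^2,0]$, and Shi's local estimate \cite[Theorem 13.1]{Ham95} gives $|{\na\Rm}|\le C\rho^{-3}$ on $B(q,\rho/2)$. Hence $|{\Rm}|\ge\frac12\rho^{-2}$ on $B(q,c\rho)$, for some $c\le\frac12$. For each $r\in[\rho,\rho_0]$, we deduce from \eqref{vol} and Lemma \ref{CGB} that
\[
\frac{V(q,r)}{r^4}\le C\,\frac{V(q,c\rho)}{\rho^4}\le C\int_{B(q,r/2)}|{\Rm}|^2\le C\delta^{-6}r^{-2}\int_{B(q,r)}|{\Ric}|^2.
\]
The expression in parentheses in Lemma \ref{scales}, taken at $q$, is thus at least $c\delta^6$ for all such $r$. That lemma now gives $\delta^6\ln(\rho_0/\rho)\le C$.

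(2) As $R\le1$, the condition is necessary. Conversely, suppose that $|{\Rm}|\le\Lambda$ on $Z_\delta$, with $\Lambda\geq1$. A path from $M\setminus Z_\delta$ to $Z_{\delta/2}$ contains a subpath in $Z_\delta$ along which $|\na f|$ changes by $\delta/2$. Since $|\na^2f|\le C\Lambda$ on $Z_\delta$, the length of the path is at least $c\delta/\Lambda$. Part (1), applied with $\delta/2$, shows that $|{\Rm}|$ is bounded on $M\setminus Z_\delta$. So it is bounded on $M$, and Theorem \ref{CMZ} gives \eqref{pinch}.
\end{proof}

\section{Uniform estimates in the finite toric case}

We first fix coordinates on $\cM$. It is the union of charts $U_k\cong\C^2$, $k\in\Z$, whose coordinates are expressed in terms of the coordinates $(\zeta,w)$ of the open orbit $(\C^*)^2$ by
\[
p_k=\zeta w^{k+1},\qquad q_k=\zeta^{-1}w^{-k}.
\]
The origin of $U_k$ is $o_k$, and $D_k=\{p_k=0\}\cup\{q_{k-1}=0\}$. The function $w=p_kq_k$ is holomorphic on $\cM$ and its zero set is $\bigcup_kD_k$. The complement of $U_k$ is the union of the $D_j$ with $j\ne k,k+1$. Let $\T$ be the compact $2$-torus acting on $\cM$, and write
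\[
\zeta=e^{(\xi+i\eta_1)/2},\qquad w=e^{(s+i\eta_2)/2},\qquad t=|w|^2=e^s.
\]
The vector fields $\p_\xi$ and $\p_s$ extend to real holomorphic vector fields on $\cM$, and
\begin{equation}\label{weights}
\p_sp_k=\tfrac{k+1}2\,p_k,\qquad\p_sq_k=-\tfrac k2\,q_k.
\end{equation}
When working in a chart $U_k$, we also use
\begin{equation}\label{ab}
\alpha=\ln|p_k|^2=\xi+(k+1)s,\qquad\beta=\ln|q_k|^2=-\xi-ks,
\end{equation}
for which $\p_\alpha=\p_s-k\p_\xi$ and $\p_\beta=\p_s-(k+1)\p_\xi$. If an invariant K\"ahler form on the open orbit is written as $2i\p\bar\p\varphi(\xi,s)$, then the metric is given by the Hessian $D^2\varphi$ in the variables $(\xi,s)$, plus the same matrix in the variables $(\eta_1,\eta_2)$. In particular $\na\varphi_\xi=\p_\xi$ and $\na\varphi_s=\p_s$.

Fix $(a_k)$ and $h$ as in Theorem \ref{exist}. Define
\[
v_k=(a_k,h(a_k)),\qquad\ell_k(x,y)=y-h(a_k)-k(x-a_k).
\]
The polygon $P=\{y\ge h(x)\}$ is the intersection of the half planes $\{\ell_k\ge0\}$, and its vertices are the $v_k$. For $N\ge1$ let
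\[
P_N=\bigcap_{|k|\le N}\{\ell_k\ge0\}=\{y\ge h_N(x)\},\qquad\cM_N=\bigcup_{-N\le k<N}U_k.
\]
Then $0\le h_N\le h$, and $|x|\le y+\max\{a_0,-a_{-1}\}$ on $P_N$. For each $Y$, the sets $P_N\cap\{y\le Y\}$ and $P\cap\{y\le Y\}$ coincide when $N$ is large.

The surface $\cM_N$ is the minimal resolution of the $A_{2N-1}$ singularity $\C^2/\Z_{2N}$, by means of
\[
p_{N-1}=z_1^{2N},\qquad q_{-N}=z_2^{2N},\qquad w=z_1z_2.
\]
This resolution is crepant and equivariant, with exceptional curves $D_k$, $|k|<N$. For every $N$, the field $\p_s$ is one quarter of the Euler vector field of $\C^2$. Let $\sigma=\ln(|z_1|^2+|z_2|^2)$, and let $\hat g$ be the metric on $\{\sigma>0\}$ with K\"ahler form $2i\p\bar\p(2\sigma^2)$. We need the following special case of the theorem of Conlon-Deruelle, in which we have multiplied their metrics by $8$.

\begin{Theorem}\cite[Theorem A]{CD20}\label{CD}
Each K\"ahler class of $\cM_N$ contains a complete steady gradient K\"ahler-Ricci soliton $g$ with $\Ric=\frac12\mathcal L_{\p_s}g$ and $\mathcal L_{J\p_s}g=0$, such that
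\[
\big|\hat\na^i\mathcal L_{\p_s}^{j}(g-\hat g)\big|_{\hat g}=O(\sigma^{-\varepsilon-i/2-j})\quad\text{as }\sigma\to\infty
\]
for all $\varepsilon\in(0,1)$ and $i,j\ge0$. It is unique up to the flow of $\p_s$.
\end{Theorem}

\begin{Lemma}\label{finite}
There are a complete $\T$-invariant K\"ahler metric $g_N$ on $\cM_N$ and an invariant map $\mu_N=(x,y):\cM_N\to P_N$, with $\na x=\p_\xi$ and $\na y=\p_s$, such that the following hold.
\begin{enumerate}[(a)]
\item For $|k|<N$, the area of $D_k$ is $4\pi(a_k-a_{k-1})$. For $|k|\le N$, the function $\ell_k\circ\mu_N$ vanishes on $D_k$ and is positive on the open orbit.
\item On the open orbit the K\"ahler form is $2i\p\bar\p\varphi(\xi,s)$, where $(\varphi_\xi,\varphi_s)=(x,y)$ and
\begin{equation}\label{MA}
\det D^2\varphi=e^{s-y}.
\end{equation}
For $-N\le k<N$, the function $\psi=\varphi-a_k\xi-h(a_k)s$ extends smoothly to $U_k$, where it satisfies $\psi_\alpha=\ell_k$, $\psi_\beta=\ell_{k+1}$, and $\det(\psi_{i\bar j})=e^{-y}$ in the coordinates $(p_k,q_k)$.
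\item The function $f=-y$ satisfies \eqref{soliton} and \eqref{normal}. Also $|\na y|\le1$, $\D x=0$, and $\D y=1$.
\item The function $y$ is proper, and $e^y\le t+C_Ne^{N|x|}$ for some constant $C_N$.
\end{enumerate}
\end{Lemma}

\begin{proof}
The monomial $\zeta w^k$ defines a holomorphic map $\cM\to\C\mathbb P^1$ which has degree one on $D_k$ and is constant on every other $D_j$. For $|k|<N$, pull back by this map the Fubini-Study form of area $4\pi(a_k-a_{k-1})$. Add these forms together with $i\p\bar\p(|p_{N-1}|^2+|q_{-N}|^2)$. The result is a K\"ahler form on $\cM_N$ with the areas in (a). Let $g_N$ be the soliton given by Theorem \ref{CD} in its class.

If $\theta\in\T$, then by uniqueness $\theta^*g_N$ is the pull-back of $g_N$ by the flow of $\p_s$ at some time $\tau$. The composition of $\theta$ with the flow at time $-\tau$ is an isometry fixing $o_0$. By \eqref{weights}, its differential there has an eigenvalue of modulus $e^{-\tau/2}$. So $\tau=0$, and $g_N$ is $\T$-invariant. As $\cM_N$ is simply connected, there are invariant functions $x,y$ with gradients $\p_\xi,\p_s$, and $\Ric=\na^2y$.

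On $U_k\cong\C^2$, the K\"ahler form is $2i\p\bar\p\psi$ for a smooth invariant function $\psi$. The function $\psi_\alpha$ vanishes on $\{p_k=0\}$, is strictly increasing in $\alpha$, and has gradient $\p_\alpha$. So it equals $y-kx$ up to a constant. In the same way $\psi_\beta$ vanishes on $\{q_k=0\}$ and equals $y-(k+1)x$ up to a constant. On $D_k$, the function $x$ increases from $o_{k-1}$ to $o_k$, and the area of $D_k$ is $4\pi(x(o_k)-x(o_{k-1}))$. After adding constants to $x$ and $y$, we therefore have $\mu_N(o_k)=v_k$, $\psi_\alpha=\ell_k$, and $\psi_\beta=\ell_{k+1}$ for all $-N\le k<N$. This proves (a). It also shows that the functions $\psi+a_k\xi+h(a_k)s$ agree up to constants, which defines $\varphi$.

The soliton equation says that $\ln\det(\psi_{i\bar j})+y$ is pluriharmonic on $U_k$. Being $\T$-invariant, it is constant. As $\det D^2\varphi=t\det(\psi_{i\bar j})$, we obtain \eqref{MA} up to a positive constant factor.

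We turn to the behavior at infinity. In this paragraph, constants may depend on $N$. Put $\alpha_i=\ln|z_i|^2$ and $\lambda=e^{\alpha_1-\sigma}$. Then $\p_{\alpha_1}=\p_s+N\p_\xi=\na\ell_{-N}$, and $\{z_1=0\}$ corresponds to $D_{-N}$. The function $\hat\varphi=\sigma^2/2$ of $(\alpha_1,\alpha_2)$ satisfies
\[
\det D^2\hat\varphi=\sigma\lambda(1-\lambda),\qquad\hat\varphi_{\alpha_1}=\sigma\lambda,\qquad\hat\varphi_{ss}=\tfrac14.
\]
By Theorem \ref{CD}, we have $C^{-1}D^2\hat\varphi\le D^2\varphi\le CD^2\hat\varphi$ on some region $\{\sigma\ge\sigma_0\}$. There $\p_sy=\varphi_{ss}\ge c$ while $\p_s\sigma=\frac12$, so $y$ is proper. Consider a point with $\sigma\ge\sigma_0+1$ and $\alpha_1\le\alpha_2$. Then $\lambda\le\frac12$ and $\alpha_2\ge\sigma_0$, and so
\[
\ell_{-N}=\int_{-\infty}^{\alpha_1}\varphi_{\alpha_1\alpha_1}\le C\int_{-\infty}^{\alpha_1}\hat\varphi_{\alpha_1\alpha_1}=C\sigma\lambda\le C\det D^2\varphi.
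\]
If $\alpha_2\le\alpha_1$, the same holds for $\ell_N$. Thus $\det D^2\varphi\ge c\min\{\ell_N,\ell_{-N}\}$ outside a compact set, and consequently
\begin{equation}\label{detlow}
\det D^2\varphi\ge1\quad\text{wherever }y\ge N|x|+C.
\end{equation}

Pulling back $g_N$ and $\mu_N$ by the flow of $\p_s$ preserves \eqref{detlow}, and allows us to make the constant factor in \eqref{MA} equal to $1$. This completes (b), and (d) follows from \eqref{MA} and \eqref{detlow}. Finally, the volume density in the coordinates $(\xi,s,\eta_1,\eta_2)$ is $\det D^2\varphi=e^{s-y}$. Hence
\[
R=\Delta y=\p_s(s-y)=1-|\na y|^2,\qquad\Delta x=\p_\xi(s-y)=-\la\na x,\na y\ra.
\]
Since $R\ge0$ by \cite{Che09}, we get (c).
\end{proof}

We now change variables. For fixed $s$, the function $x=\varphi_\xi$ is strictly increasing in $\xi$. By Lemma \ref{finite}(d) the map $(x,t)$ is proper on $\cM_N$, so $x$ ranges over all of $\R$. We may therefore use $(x,t)\in\R\times(0,\infty)$ in place of $(\xi,s)$, and we define
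\[
E(x,t):=e^y.
\]
On $\{w=0\}$ we have $y=h_N(x)$. By the properness of $(x,t)$, the function $E$ extends continuously to $t=0$, with $E(x,0)=e^{h_N(x)}$.

Regard $\xi$ and $y$ as functions of $(x,t)$, while keeping $\varphi$ as a function of $(\xi,s)$. The chain rule gives
\[
\xi_x=\frac1{\varphi_{\xi\xi}},\qquad y_x=\frac{\varphi_{\xi s}}{\varphi_{\xi\xi}}=-t\xi_t,\qquad ty_t=\frac{\det D^2\varphi}{\varphi_{\xi\xi}}\le\varphi_{ss}=|\na y|^2\le1.
\]
In combination with \eqref{MA}, this shows that
\begin{equation}\label{Et}
0<E_t=\xi_x=|\na x|^{-2}\le E/t,\qquad D^2\varphi=E_t\,dx^2+ty_t\,ds^2.
\end{equation}
Differentiating $y_x=-t\xi_t$ in $x$, we arrive at
\begin{equation}\label{PDE}
(\ln E)_{xx}+tE_{tt}=0.
\end{equation}
For fixed $x$, the function $y$ increases from $h_N(x)$ to $\infty$ as $t$ runs through $(0,\infty)$. So $(\varphi_\xi,\varphi_s)$ is a diffeomorphism from $\R^2$ onto the interior of $P_N$. After a pull-back by the flow of $\p_\xi$, which does not affect Lemma \ref{finite}, and the addition of a constant to $\varphi$, we may assume from now on that
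\begin{equation}\label{base}
\varphi(0,0)=\varphi_\xi(0,0)=0.
\end{equation}

\begin{Lemma}\label{comp}
Let $\Omega$ be a bounded open rectangle in $\{t>0\}$. Let $W>0$ be a smooth function on $\Omega$ with
\[
W_{tt}<0,\qquad(\ln W)_{xx}+tW_{tt}\le0.
\]
If $E/W$ extends continuously to $\overline\Omega$ and is at most $1$ on $\p\Omega$, then $E\le W$ in $\Omega$.
\end{Lemma}

\begin{proof}
Otherwise $E/W$ has an interior maximum $\lambda>1$. At that point both $\ln E-\ln W$ and $E-\lambda W$ are maximal. Hence $(\ln E)_{xx}\le(\ln W)_{xx}$ and $E_{tt}\le\lambda W_{tt}<W_{tt}$, in contradiction with \eqref{PDE}.
\end{proof}

The next proposition is the key estimate, and it is where the condition $\gamma<2$ is used.

\begin{Proposition}\label{C0}
For each $L>0$ there is a constant $C=C(A,\gamma,L)$ such that, for all $N$,
\[
E(x,t)\le C\quad\text{and}\quad y(x,t)-h_N(x)\le C\sqrt t\qquad\text{whenever }|x|\le L,\ 0\le t\le1.
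\]
\end{Proposition}

\begin{proof}
For positive constants $b_0,b_1,\kappa,T$, the function
\begin{equation}\label{barrier}
W=\left(b_0+b_1t+2\kappa^2\,t\ln\frac Tt\right)\sec^2(\kappa x)
\end{equation}
on $\{|x|<\frac\pi{2\kappa},\ 0<t<T\}$ satisfies $(\ln W)_{xx}=2\kappa^2\sec^2(\kappa x)=-tW_{tt}$. It tends to $\infty$ along the two vertical sides. Define
\[
L_j=2^{j^2},\qquad T_j=\exp\big((2A+1)L_j^\gamma\big),\qquad B_j=\sup_{|x|\le L_{j-1}}\frac{E(x,T_j)}{T_j}\qquad(j\ge1).
\]
We apply Lemma \ref{comp} to \eqref{barrier} with
\[
\kappa=\frac\pi{2L_j},\qquad T=T_{j+1},\qquad b_0=\exp(2AL_j^\gamma),\qquad b_1=B_{j+1}.
\]
The boundary condition holds at $t=0$ by \eqref{growth}, and at $t=T_{j+1}$ by the definition of $B_{j+1}$. Evaluating the inequality $E\le W$ at $t=T_j$ and $|x|\le L_{j-1}$, we obtain
\[
B_j\le m_j(B_{j+1}+\varepsilon_j),\qquad m_j=\sec^2\frac{\pi L_{j-1}}{2L_j},\qquad\varepsilon_j=e^{-L_j^\gamma}+5(2A+1)\frac{L_{j+1}^\gamma}{L_j^2}.
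\]
The product of the $m_j$ converges because $L_{j-1}/L_j=2^{1-2j}$. The sum of the $\varepsilon_j$ converges because $\gamma<2$. For each fixed $N$, Lemma \ref{finite}(d) gives
\[
\limsup_{j\to\infty}B_j\le1+\limsup_{j\to\infty}C_Ne^{NL_{j-1}}/T_j=1.
\]
By iteration, all the $B_j$ are bounded by $\big(\prod m_i\big)\big(1+\sum\varepsilon_i\big)$, which depends only on $A$ and $\gamma$. Choose $j$ with $L_{j-1}\ge L$. As $E$ increases with $t$, we get $E\le B_jT_j$ on $[-L,L]\times[0,1]$. This is the first estimate.

For the second, fix $|x_*|\le L$. On $\Omega=(x_*-1,x_*+1)\times(0,1)$ consider
\[
W=e^{h_N(x_*)}+\Lambda\varrho,\qquad\varrho=\sqrt{(x-x_*)^2+4t}.
\]
Since $W\ge1$,
\[
(\ln W)_{xx}\le\frac{W_{xx}}W\le\frac{4\Lambda t}{\varrho^3}=-tW_{tt}.
\]
Take $\Lambda$ larger than the supremum of $E$ on $\Omega$ and the Lipschitz constant of $e^{h_N}$ on $[x_*-1,x_*+1]$. By the first estimate, the convexity of $h_N$, and \eqref{growth}, we can choose $\Lambda$ in terms of $A,\gamma,L$ alone. Then $E\le W$ on $\p\Omega$, and Lemma \ref{comp} gives $E(x_*,t)-e^{h_N(x_*)}\le2\Lambda\sqrt t$. The second estimate follows, since $y\ge h_N\ge0$.
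\end{proof}

\section{Unbounded curvature in the infinite toric case}

We now let $N\to\infty$. Unless otherwise stated, constants in this section may depend on the sequence $(a_k)$ and on the compact sets under consideration, but never on $N$, which is taken to be large. We begin with a Bernstein-type estimate.

\begin{Lemma}\label{Bern}
On $(\cM_N,g_N)$, let $0\le\chi\le1$ be smooth and compactly supported, with $|\na\chi|+|\D\chi|\le\Lambda$. If $v$ is a real function with $\D v=\lambda v$ near $\supp\chi$, where $\lambda$ is a constant and $|\lambda|\le\Lambda$, then
\[
\chi|\na v|\le C(\Lambda)\sup_{\supp\chi}|v|.
\]
In particular, $|\na x|\le C(1+y)$ on $\cM_N$.
\end{Lemma}

\begin{proof}
By \eqref{soliton} and the Bochner formula, $\D|\na v|^2=2|\na^2v|^2+2\lambda|\na v|^2$. So $G=\chi^2|\na v|^2+Bv^2$ satisfies
\[
\D G\ge\big(2B-C(\Lambda)\big)|\na v|^2-2B\Lambda v^2.
\]
Take $B=B(\Lambda)$ large. At a maximum point of $G$ on $\supp\chi$, either $\chi=0$ or $|\na v|^2\le C(\Lambda)v^2$. This gives the first assertion. For the second, take $v=x$ and $\chi=\chi_0(y-y_*)$, where $y_*\ge0$ is arbitrary and $\chi_0$ is a fixed cutoff function supported in $[-1,1]$ with $\chi_0(0)=1$. Then use Lemma \ref{finite}(c),(d) and $|x|\le y+C$.
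\end{proof}

Let $u=x\xi+ys-\varphi$ be the Legendre transform of $\varphi$. It is a convex function on the interior of $P_N$, with $(u_x,u_y)=(\xi,s)$. By \eqref{base}, $u\ge0$.

\begin{Lemma}\label{ubound}
For each $Y$, we have $u\le C(Y)$ on $\{y\le Y\}$.
\end{Lemma}

\begin{proof}
Choose $L$ so that $|x|\le L$ on $P_N\cap\{y\le Y\}$. Consider first the curve $\{t=1,\ |x|\le L\}$. By Proposition \ref{C0} it lies in $\{y\le Y'\}$, for some $Y'\ge Y$ independent of $N$. Along it $\xi_x\le E\le C$ by \eqref{Et}. By \eqref{base} we also have $\xi=0$ at $x=0$, and $\varphi(\xi,0)\ge0$. Hence $u\le x\xi\le C$ on this curve.

On $\{y\le Y'\}$, Lemma \ref{Bern} and \eqref{Et} give $E_t\ge c$, and so $t\le CE\le C$. On the other hand, Proposition \ref{C0} gives $t\ge\min\{1,c(y-h_N(x))^2\}$ when $|x|\le L$. Therefore
\[
|u_y|=|\ln t|\le C+2\left|\ln\big(y-h_N(x)\big)\right|\quad\text{for }|x|\le L,\ h_N(x)<y\le Y'.
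\]
The right side is integrable in $y$. Integrating along vertical lines from the curve above proves the lemma.
\end{proof}

\begin{Lemma}\label{C2}
Fix a Hermitian metric $g_*$ on $\cM$. For each $Y$ there are a compact set $K_Y\subset\cM$ and a constant $C$ such that
\[
\{y\le Y\}\subset K_Y,\qquad C^{-1}g_*\le g_N\le Cg_*\quad\text{on }\{y\le Y\}
\]
for all large $N$.
\end{Lemma}

\begin{proof}
Let $P^k$ be the set of points of $P$ at which $\ell_j>0$ for all $j\ne k,k+1$. These sets form a relatively open cover of $P$. So $P\cap\{y\le Y\}$ is a finite union of compact sets, each contained in some $P^k$. It suffices to treat $\mu_N^{-1}(S)$ for one such compact set $S\subset P^k$.

Choose $\chi_0\in C_c^\infty(\R^2)$ with values in $[0,1]$, equal to $1$ on $S$, and with $S':=P\cap\supp\chi_0\subset P^k$. Let $S''$ be a compact neighborhood of $S'$ in $P^k$. By Lemma \ref{finite}(a), $\mu_N^{-1}(S'')\subset U_k$. Neither of the vectors $e_1=(1,k+1)$ and $e_2=(-1,-k)$ decreases $\ell_k$ or $\ell_{k+1}$. So there is $\varepsilon>0$ such that $z+\varepsilon e_i$ is an interior point of $P$ whenever $z\in S''$ is. By \eqref{ab}, the convexity of $u$, and Lemma \ref{ubound}, at such points $z$ we have
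\[
\ln|p_k|^2=\p_{e_1}u(z)\le\frac{u(z+\varepsilon e_1)-u(z)}\varepsilon\le C,\qquad\ln|q_k|^2=\p_{e_2}u(z)\le C.
\]
The open orbit is dense, so $|p_k|+|q_k|\le C$ on $\mu_N^{-1}(S')$. Thus this set lies in a fixed compact subset of $U_k$.

The function $\chi=\chi_0\circ\mu_N$ satisfies $|\na\chi|+|\D\chi|\le C$, by Lemmas \ref{finite}(c) and \ref{Bern}. Holomorphic functions are harmonic, so \eqref{weights} gives
\[
\D p_k=\tfrac{k+1}2\,p_k,\qquad\D q_k=-\tfrac k2\,q_k.
\]
Applying Lemma \ref{Bern} to the real and imaginary parts, we find $|\na p_k|+|\na q_k|\le C$ on $\mu_N^{-1}(S)$. This means that the eigenvalues of $(\psi_{i\bar j})$ are bounded below there by a positive constant. Their product is $e^{-y}\le1$, so they are also bounded above.
\end{proof}

\begin{Lemma}\label{ybound}
On each compact subset of $U_k$, the functions $|\psi|$ and $y$ are bounded independently of $N$.
\end{Lemma}

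\begin{proof}
In the coordinates $(\xi,s)$ we have
\[
|\p_sy|\le1,\qquad|\p_\xi y|=|\la\na x,\na y\ra|\le C(1+y).
\]
At $(\xi,s)=(0,0)$ we have $y=\ln E(0,1)\le C$. Hence $y$, $x$, and $\varphi$ are uniformly bounded on compact subsets of the $(\xi,s)$-plane.

For every interior point $z$ of $P_N$ we have $\varphi\ge\la z,(\xi,s)\ra-u(z)$. Letting $z\to v_k$ and using Lemma \ref{ubound}, we see that $\psi\ge-C$ on $U_k$. Now $\psi$ is convex and increasing in both $\alpha$ and $\beta$. So on the polydisc $\{\alpha,\beta\le b\}$, where $b$ is any fixed number,
\[
\psi\le\psi(b,b)\le C,\qquad0\le\ell_k=\psi_\alpha\le\psi(\alpha+1,\beta)-\psi(\alpha,\beta)\le\psi(b+1,b)+C\le C.
\]
The same bound holds for $\ell_{k+1}$. As $y$ is an affine function of $\ell_k$ and $\ell_{k+1}$, the lemma follows.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{exist}}]
By Lemmas \ref{finite}, \ref{C2}, and \ref{ybound}, on each polydisc in $U_k$ we have
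\[
|\psi|\le C,\qquad C^{-1}\mathrm{Id}\le(\psi_{i\bar j})\le C\,\mathrm{Id},\qquad\det(\psi_{i\bar j})=e^{-y}.
\]
Since $|\na y|\le1$, the right side of the equation is uniformly Lipschitz. For a solution of the complex Monge-Amp\`ere equation whose right side is H\"older continuous and bounded away from zero, bounds on the solution and on its Laplacian imply an interior $C^{2,\nu}$ bound for some $\nu>0$ \cite{Wan12,TWWY15}. The function $y$ is an affine combination of $\psi_\alpha=\operatorname{Re}(p_k\p_{p_k}\psi)$ and $\psi_\beta=\operatorname{Re}(q_k\p_{q_k}\psi)$. So Schauder estimates then give uniform interior bounds on all derivatives of $\psi$.

A diagonal subsequence of $(g_N,\mu_N)$ therefore converges smoothly on compact subsets of $\cM$. The limit consists of a $\T$-invariant K\"ahler metric $g$ and functions $x$ and $y\ge0$, with
\[
\na y=\p_s,\qquad\Ric=\na^2y,\qquad R+|\na y|^2=1,\qquad|\na y|\le1.
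\]
The curves $D_k$ keep their areas. By Lemma \ref{C2}, the limit function satisfies $\{y<Y\}\subset K_Y$ for every $Y$. Thus $y$ is proper and $1$-Lipschitz, and it follows that $g$ is complete.

Set $f=-y$. At the zero $o_k$ of $\p_s$, the endomorphism $\Ric=\na\p_s$ is the linearization of $\p_s$. By \eqref{weights}, its eigenvalues are $\frac{k+1}2$ and $-\frac k2$, each with real multiplicity two. In particular $g$ is not Ricci flat, so $0<R\le1$.
\end{proof}

To make $\Rm$ grow quickly we shall shrink some of the curves $D_k$. For this we need to know that they do not move far away as they shrink.

\begin{Lemma}\label{dist}
For each $L$ there is a constant $d(A,\gamma,L)$ with the following property. If $a_0$, $|a_{k-1}|$, and $|a_k|$ are at most $L$, then on the soliton just constructed every point of $D_k$ is within distance $d(A,\gamma,L)$ of $o_0$.
\end{Lemma}

\begin{proof}
Here constants depend only on $A,\gamma,L$. We work first with $g_N$, and use curves in $\{\eta_1=\eta_2=0\}$, whose lengths are computed from \eqref{Et}. The curve $\{t=1,\ |x|\le L\}$ has length at most $C$, since $E_t\le E\le C$ on it. For $|x_*|\le L$, the Cauchy-Schwarz inequality and Proposition \ref{C0} bound the length of the curve $\{x=x_*,\ 0<t\le1\}$ by
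\[
\sum_{j\ge0}\int_{-j-1}^{-j}\sqrt{ty_t}\,ds\le\sum_{j\ge0}\big(y(x_*,e^{-j})-h_N(x_*)\big)^{1/2}\le C.
\]
This curve ends on $\{w=0,\ x=x_*\}$. That set is a single $\T$-orbit, because $x$ is strictly monotone along the chain of curves $D_j$ modulo $\T$. For $x_*=a_0$ it is the point $o_0$. As $o_0$ is fixed by $\T$, every point of $D_k$ is joined to $o_0$ by a path of $g_N$-length at most $C$. Since $|\na y|\le1$, Lemma \ref{C2} shows that these paths stay in a compact set independent of $N$. Hence the bound passes to the limit.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{example}}]
Choose an increasing sequence $r_m\to\infty$ with $r_m>d(2,\frac32,m^2+1)$, and put $\varepsilon_m=(1+F(r_{m+1}))^{-1}$. Define
\[
a_{2m-2}=m^2,\qquad a_{2m-1}=m^2+\varepsilon_m\quad(m\ge1),\qquad a_{-1-k}=-a_k\quad(k\ge0).
\]
Then $h$ is even, and its slope at $x>0$ is at most $2\sqrt x$. So \eqref{growth} holds with $A=2$ and $\gamma=\frac32$, regardless of the values of the $\varepsilon_m$. The soliton given by Theorem \ref{exist} has properties (1) and (2).

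The sphere $D_{2m-1}$ has area $4\pi\varepsilon_m$, and it lies in $B(o_0,r_m)$ by Lemma \ref{dist}. It is totally geodesic, being a component of the fixed set of a circle in $\T$. By the Gauss-Bonnet theorem, the sectional curvature of $g$ is at least $1/\varepsilon_m$ on one of its tangent planes. For $r\in[r_m,r_{m+1}]$ we conclude that
\[
\sup_{B(o_0,r)}|{\Rm}|\ge\frac1{\varepsilon_m}>F(r_{m+1})\ge F(r).
\]
This is property (3).
\end{proof}

\end{document}
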